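\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{claim}[theo]{Claim}
\newtheorem{conj}[theo]{Conjecture}
\theoremstyle{definition}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\av}{\operatorname{av}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[Images of manifolds with positive holomorphic sectional curvature]
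{On the images of K\"ahler and Hermitian manifolds\\ with positive holomorphic sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 32Q10, Secondary 53C55, 14M22, 14C05.}
\keywords{Holomorphic sectional curvature, Hermitian metrics, Finsler metrics, rational connectedness, Hilbert schemes of points.}

\begin{abstract}
Matsumura proved that a compact K\"ahler manifold with semi-positive holomorphic sectional curvature does not dominate a variety of general type. For K\"ahler metrics, we show that it suffices to assume that the pointwise minimum of the curvature has non-negative integral. For Hermitian metrics, we characterize the images of compact manifolds with positive holomorphic sectional curvature, and we show that varieties of general type occur among them. This disproves Yang's conjecture that a compact K\"ahler manifold with such a Hermitian metric is projective and rationally connected.
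\end{abstract}

\maketitle

\section{Introduction}\label{Sec-1}

Yau asked in \cite{Yau82} whether a compact K\"ahler manifold with positive holomorphic sectional curvature is projective and rationally connected. Heier--Wong \cite{HW20} proved the rational connectedness for projective manifolds, and Yang \cite{Yan18} settled the question in general.

For semi-positive curvature, the main theorem of Matsumura's paper \cite{Mat20} says that the canonical bundle of a smooth projective variety dominated by such a manifold is not big. This has since grown into a structure theorem \cite{Mat22, ZZ23, Mat25}: the manifold is a locally constant fibration, with rationally connected fiber, over a finite \'etale quotient of a torus. See \cite{ZZ25} for intermediate curvature conditions and conformally K\"ahler metrics.

The theorem of \cite{Mat20} and the structure theorem both assume that the curvature has a pointwise sign and that the metric is K\"ahler. In this paper, we study whether these two assumptions are needed. The first one can be replaced by an integral condition.

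\begin{theo}\label{thm-K}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n\geq 2$, and let $\kappa(x)$ be the minimum of the holomorphic sectional curvature at $x\in X$.
\begin{enumerate}
\item For every dominant meromorphic map $\phi\colon X\dashrightarrow Y$ to a compact K\"ahler manifold of dimension $m\geq1$, we have
$$
\int_X \phi^*c_1(K_Y)\wedge\omega^{n-1}\leq-\frac{m(m+1)}{4\pi n}\int_X\kappa\,\omega^n .
$$
In particular, $K_Y$ is not big if $\int_X\kappa\,\omega^n\geq0$.
\item If $\int_X\kappa\,\omega^n\geq0$, then either $X$ is projective and rationally connected, or $\kappa\equiv0$.
\end{enumerate}
\end{theo}

Equality holds in (1) for the identity map of $\PP^n$ with the Fubini--Study metric. By (2), the structure theorem remains valid whenever $\int_X\kappa\,\omega^n\geq0$, and Problem 5.10 (1) of Fan--Wang--Yang--Yau \cite{FWYY26} has an affirmative answer.

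It was expected that the second assumption could also be dropped, the curvature being that of the Chern connection.

\begin{conj}[{\cite[Conjecture 1.9]{Yan20}}]\label{conj}
A compact K\"ahler manifold that admits a Hermitian metric with quasi-positive holomorphic sectional curvature is projective and rationally connected.
\end{conj}

Such a manifold has Kodaira dimension $-\infty$ \cite{Yan16}. The conclusion is known for surfaces with positive curvature \cite{Yan18} and for metrics with positive real bisectional curvature \cite{ZZ23}. The counterpart for quasi-negative curvature was recently proved by Wan \cite{Wan26}.

We determine exactly which manifolds are images of positively curved Hermitian manifolds. A \emph{gauge} on a complex manifold $Y$ is an upper semi-continuous function $G\colon T_Y\to[0,\infty)$ such that $G(cv)=|c|G(v)$ for $c\in\C$ and $\log G(f'(t))$ is subharmonic (possibly $\equiv-\infty$) for every holomorphic disc $f$ in $Y$. Symmetric differentials and metrics with semi-negative holomorphic sectional curvature give examples.

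\begin{theo}\label{thm-H}
For a compact complex manifold $Y$, the following conditions are equivalent.
\begin{enumerate}
\item For some $N$, the product $Y\times(\PP^1)^N$ admits a Hermitian metric with positive holomorphic sectional curvature.
\item $Y$ is the image, under a holomorphic map, of a compact Hermitian manifold with positive holomorphic sectional curvature.
\item $Y$ has no non-zero gauge.
\end{enumerate}
\end{theo}

Condition (3) does not restrict the sign of the canonical bundle.

\begin{theo}\label{thm-S}
Let $S$ be a compact complex surface with $H^0(S,\Omega^1_S)=0$. Then the Hilbert scheme $S^{[m]}$ of $m$ points has no non-zero gauge for all sufficiently large $m$.
\end{theo}

\begin{cor}\label{cor}
Each of the following admits a Hermitian metric with positive holomorphic sectional curvature:
\begin{itemize}
\item a projective manifold $Y\times(\PP^1)^N$, where $\dim Y>0$ and $K_Y$ is nef and big;
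\item a compact K\"ahler manifold that is not projective.
\end{itemize}
Thus the main theorem of \cite{Mat20} is false for Hermitian metrics, and both conclusions of Conjecture \ref{conj} are false, even for strictly positive curvature.
\end{cor}

We obtain no explicit bounds for $m$ and $N$, and we do not know the smallest dimension of a counterexample. The corollary should be compared with \cite{QSZ26}, where it is shown that RC positivity of the tangent bundle does not imply rational connectedness.

To prove Theorem \ref{thm-H}, we first derive from (3) a positively curved Finsler metric $F$ on $Y$. We then make $F$ Hermitian by adding variables that record the direction of a tangent vector $w$ of $Y$. A point of $(\PP^1)^N$ determines a matrix. If this matrix fixes $w$, then $F$ can be replaced to second order by a Hermitian form. If it does not, a large positive term, coming from an ample line bundle on an elliptic curve, dominates the curvature.

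In Section \ref{Sec-2}, we express curvature by means of discs and construct the Finsler metric. Sections \ref{Sec-3}, \ref{Sec-4}, and \ref{Sec-5} contain the proofs of the three theorems.

All manifolds are connected. The letters $c$ and $C$ denote positive constants that may change from line to line, unless otherwise specified, and $a\lesssim b$ means $a\leq Cb$.

\section{Preliminaries}\label{Sec-2}

\subsection{Curvature along discs}
For a holomorphic disc $f$ in $X$ and a function $\psi$ on $T_X$, we denote by $\partial\psi$, $\dbar\psi$, and $\cL\psi$ the derivatives $\partial_t$, $\partial_{\bar t}$, and $\partial_t\partial_{\bar t}$ of $\psi(f'(t))$ at $t=0$. They depend only on the $2$-jet of $f$. We put $|d\psi|=|\partial\psi|+|\dbar\psi|$. A Hermitian metric $h$, regarded as the function $v\mapsto|v|_h^2$, satisfies
\begin{equation}\label{eq-disc}
\cL h=|\nabla_tf'|_h^2-R_h(v,\bar v,v,\bar v),\qquad v=f'(0).
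\end{equation}
Hence the holomorphic sectional curvature $H_h([v])=R_h(v,\bar v,v,\bar v)/|v|_h^4$ is positive if and only if $\cL h<0$ for some disc with $f'(0)=v$.

We need two standard facts on K\"ahler metrics.

\begin{lemm}[{\cite{Ber66}, \cite[Lemma 6.1]{Yan18}}]\label{lem-K}
Let $R$ be the curvature tensor of a K\"ahler metric at a point.
\begin{enumerate}
\item If $e_1,\dots,e_m$ are orthonormal, then $\sum_{i,j}R(e_i,\bar e_i,e_j,\bar e_j)$ is $m(m+1)/2$ times the mean value of $H$ on their span.
\item If a unit vector $e$ minimizes $H$, then $2R(e,\bar e,u,\bar u)\geq H([e])$ for every unit vector $u\perp e$.
\end{enumerate}
\end{lemm}

\subsection{Gauges and Finsler metrics}

\begin{lemm}\label{lem-G}
Let $G$ be a gauge on $Y$.
\begin{enumerate}
\item $\log G$ is plurisubharmonic on each tangent space.
\item If $G$ vanishes over the complement of a proper analytic subset, then $G=0$.
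\item If $Y$ is compact and has a Hermitian metric $h$ with $H_h>0$, then $G=0$.
\end{enumerate}
\end{lemm}

\begin{proof}
For (1), use the discs $y+\e(tv+t^2w/2)$ and let $\e\to0$. For (2), note that every vector is tangent to a disc not contained in the subset. For (3), suppose that $G^2/h$ has a positive maximum at $v$. By \eqref{eq-disc}, there is a disc with $f'(0)=v$ and $\cL\log h<0$. Then $\log G(f')$ violates the sub-mean value inequality at $0$.
\end{proof}

A \emph{spray} on $Y$ assigns smoothly to each $w\neq0$ in $T_Y$ the $2$-jet of a disc with $f'(0)=w$. In coordinates it is given by $f''(0)=\Gamma(y,w)$, and we require $\Gamma(y,cw)=c^2\Gamma(y,w)$.

\begin{prop}\label{prop-F}
Let $Y$ be a compact complex manifold with no non-zero gauge. Then there are a smooth function $F>0$ on $T_Y\setminus 0$ with $F(cw)=|c|^2F(w)$ and a spray along which $\cL F<0$.
\end{prop}

The proof uses Perron's method, in the spirit of Poletsky's disc envelopes \cite{Pol91}, followed by a smoothing of corners (cf.\ \cite{DF85}).

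\begin{proof}
Let $M$ be the bundle of lines in $T_Y$. A \emph{weight} is a function on $T_Y\setminus0$ with $\psi(cw)=\psi(w)+\log|c|^2$. The difference of two weights is a function on $M$.

Let $V\subset T_M$ be the holomorphic subbundle spanned by the tangent vectors of lifts of discs. A \emph{direction} is a vector $\xi\in V$, taken up to a phase, whose image in $T_Y$ has length one for a fixed metric. The directions form an affine bundle over $M$, and $\cL_\xi\psi=\partial\dbar\psi(\xi,\bar\xi)$ is defined for every smooth weight.

It suffices to find a smooth weight $\psi$ and a smooth field of directions along which $\cL\psi<0$. Indeed, after reparametrizing the discs so that $\partial\psi=0$, we can take $F=e^\psi$.

\setcounter{step}{0}
\begin{step}[A finite minimum]
Fix a smooth weight $\psi_0$. Let $\mathcal P$ be the set of weights $\psi=\min(\psi_0,\dots,\psi_J)$, where each $\psi_j$ with $j\geq1$ is smooth and has a smooth field of directions $\xi_j$ with $\cL_{\xi_j}\psi_j<0$ on $\{\psi_j=\psi\}$. This set is closed under minima. Put $u=\inf\mathcal P$.

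We show that $e^{u/2}$ is a gauge. The zeros of $f'$ are removable, so we may take coordinates $y=(y_1,y')$ with $f(t)=(t,0)$. Suppose that $u(f')$ violates the sub-mean value inequality on a small circle $|t|=r$. By monotone convergence, there are $\psi\in\mathcal P$ and a harmonic polynomial $H$ with $H>\psi(f')$ on this circle and $H(0)<u(f'(0))$. Put $p=w'/w_1$ and $q=|y'-y_1p|^2+|p|^2$, and consider
$$
\psi'=\log|w_1|^2+H(y_1)+\delta(r^2-|y_1|^2)+Kq .
$$
Along straight lines $q$ is constant, so $\cL\psi'<0$. Choose $\delta$ and $\delta'$ small, and then $K$ large. Then $\psi'(f'(0))<u(f'(0))$, and $\psi'>\psi$ on the boundary of the domain $\{|y_1|<r,\ q<\delta'\}$. Extend $\psi'$ smoothly so that $\psi'>\psi$ outside this domain. Then $\min(\psi,\psi')\in\mathcal P$, a contradiction.

By assumption $u\equiv-\infty$. By Dini's theorem, some $\psi\in\mathcal P$ satisfies $\psi<\psi_0$ everywhere. Thus $\psi=\min(\psi_1,\dots,\psi_J)$, and $\cL_{\xi_i}\psi_i<-3c$ on $K_i=\{\psi_i=\psi\}$ for some $c>0$. Fix a compact, fiberwise convex set $\cK$ of directions that contains all the $\xi_i$ in its interior.
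\end{step}

\begin{claim}\label{claim-thin}
Let $\mathcal B\subset\cK$ be compact. Suppose that for each $\xi\in\mathcal B$ there is a smooth real function $\rho$ near its base point such that $\xi\rho\neq0$ and $\rho$ vanishes at the base points of all elements of $\mathcal B$ near $\xi$. Then, for any $C,\eta>0$, there is $\beta\in C^\infty(M)$ with $\cL\beta\leq\eta$ on $\cK$ and $\cL\beta\leq-C$ on $\mathcal B$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-thin}]
Cover $\mathcal B$ by finitely many such neighborhoods, with functions $\rho_l$ and cut-off functions $\chi_l$. Choose $q\in C_c^\infty(\mathbb R)$ with $q''(0)$ very negative and $\sup q''$ very small. The function $\beta=\sum_l\chi_l\e^2q(\rho_l/\e)$ satisfies
$$
\cL_\xi\beta=\sum_l\chi_l\,q''(\rho_l/\e)|\xi\rho_l|^2+O(\e),
$$
so it has the required properties for small $\e$.
\end{proof}

\begin{step}[Smoothing the weight]
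Put $\psi_A=-A^{-1}\log\sum_je^{-A\psi_j}$ and $f_{ij}=\psi_j-\psi_i$. Then $\cL_\xi\psi_A\leq\max_j\cL_\xi\psi_j$ everywhere, and over $K_i$ we have
\begin{equation}\label{eq-min}
\cL_\xi\psi_A\leq\cL_\xi\psi_i+\max_j\Big(\cL_\xi f_{ij}-\frac AJ|\xi f_{ij}|^2\Big).
\end{equation}
Let $B_{ij}\subset K_i$ be the compact set where $\partial f_{ij}|_V=0$ and $\cL_{\xi_i}f_{ij}\geq c$. The function $\xi_if_{ij}$ vanishes on $B_{ij}$. Since $V$ is holomorphic, we have $\bar\xi_i(\xi_if_{ij})=\cL_{\xi_i}f_{ij}\neq0$ there. So Claim \ref{claim-thin} applies to $\xi_i|_{B_{ij}}$, with $\rho$ the real or imaginary part of $\xi_if_{ij}$. We obtain $\beta$ such that $\cL\beta\leq c$ on $\cK$ and $\cL_{\xi_i}(\psi_A+\beta)<0$ on a neighborhood of each $B_{ij}$ independent of $A$.

At a point of $K_i\setminus\bigcup_jB_{ij}$, a general $\xi$ near $\xi_i$ satisfies $\cL_\xi\psi_i<-3c$ and, for each $j$, either $\xi f_{ij}\neq0$ or $\cL_\xi f_{ij}<c$. By \eqref{eq-min} and compactness, for large $A$ the smooth weight $\psi=\psi_A+\beta$ has the following property: over every point of $M$, some $\xi$ in the interior of $\cK$ satisfies $\cL_\xi\psi<0$.
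\end{step}

\begin{step}[Smoothing the directions]
Each point of $M$ has arbitrarily small box neighborhoods whose faces are level sets of functions $\rho$ with $\xi\rho\neq0$ for all $\xi\in\cK$ over the box. To see this, take real coordinates that are all $C^1$-close to $\re y_1$, where $w_1\neq0$. A finite cover by such boxes gives a field of directions in $\cK$, smooth off the faces, along which $\cL\psi\leq-c'<0$.

Apply Claim \ref{claim-thin} to the part of $\cK$ over each face. After adding the resulting functions to $\psi$, the inequality $\cL\psi<0$ persists along our field, and it holds on all of $\cK$ near the faces. We can therefore smooth the field near the faces inside $\cK$. \qedhere
\end{step}
\end{proof}

\section{Proof of Theorem \ref{thm-K}}\label{Sec-3}

We combine the averaging argument of \cite{HW20} with an integration by parts along the fibers. The latter is related to Walczak's integral formula \cite{Wal90} and to the integral inequality of \cite{ZZ23}. The point here is to work with the logarithm of the norm, so that no weight appears in front of $\kappa$.

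\begin{proof}[Proof of Theorem \ref{thm-K}]
The line bundle $\phi^*K_Y$ extends across the indeterminacy locus and maps to $\Omega_X^m$. Let $\eta$ be the image of a local generator, and put $\varphi=\log|\eta|^2$. The current $\Theta=\sqrt{-1}\partial\dbar\varphi$ represents $-2\pi\phi^*c_1(K_Y)$ and is bounded below by $-C\omega$. It is smooth on the Zariski open set $X_0$ where $\phi$ is a holomorphic submersion. Hence
\begin{equation}\label{eq-deg}
-2\pi n\int_X\phi^*c_1(K_Y)\wedge\omega^{n-1}\geq\int_{X_0}(\tr\Theta)\,\omega^n .
\end{equation}
On $X_0$, put $\cV=\ker d\phi$, and let $e_1,\dots,e_m$ be an orthonormal basis of $\cV^\perp$. Curvature decreases in subbundles, so
\begin{equation}\label{eq-sub}
\Theta(v,\bar v)\geq\sum_jR(v,\bar v,e_j,\bar e_j).
\end{equation}
Lemma \ref{lem-K} gives $\tr_{\cV^\perp}\Theta\geq m(m+1)\kappa/2$.

Suppose that $m<n$, and take $\eta$ to be the pull-back of a local generator of $K_Y$. The form
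$$
\Omega=e^{-\varphi}\sqrt{-1}^{\,m^2}\eta\wedge\bar\eta\wedge\frac{\omega^{n-m-1}}{(n-m-1)!}
$$
and the form $\dbar\varphi\wedge\Omega$ are globally defined on $X_0$. Wedging a $(1,1)$-form with $\Omega$ computes its trace on $\cV$. Since $d\Omega=-d\varphi\wedge\Omega$, we have
$$
d(\sqrt{-1}\,\dbar\varphi\wedge\Omega)=(\tr_\cV\Theta-|\partial_\cV\varphi|^2)\,\frac{\omega^n}{n!}.
$$
By Stokes' theorem, every $\chi\in C_c^\infty(X_0)$ satisfies
$$
\int\chi^2(\tr_\cV\Theta)\,\omega^n\geq\frac12\int\chi^2|\partial_\cV\varphi|^2\omega^n-C\int|d\chi|^2\omega^n .
$$
A proper analytic subset has capacity zero, so we can let $\chi\to1$, with $0\leq\chi\leq1$ and $\int|d\chi|^2\omega^n\to0$. The coefficients of $\Theta|_{X_0}$ are integrable, and thus
$$
\int_{X_0}(\tr_\cV\Theta)\,\omega^n\geq\frac12\int_{X_0}|\partial_\cV\varphi|^2\omega^n\geq0 .
$$
Together with \eqref{eq-deg}, this proves the inequality in (1). Its left-hand side is non-negative if $K_Y$ is pseudo-effective, and positive if $K_Y$ is big.

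For (2), recall that a rationally connected compact K\"ahler manifold is projective. If $X$ is not rationally connected, let $Y$ be a K\"ahler model of the base of its maximal rationally connected fibration. Then $Y$ is not uniruled \cite{GHS03}, and so $K_Y$ is pseudo-effective \cite{BDPP13, Ou25}. Hence $\int_X\kappa\,\omega^n=0$, and equality holds in the estimates above. It follows that $\partial_\cV\varphi=0$ and that $H=\kappa$ on $\cV^\perp$.

If $m=n$, then $\kappa$ is constant by Schur's lemma. If $m<n$, then \eqref{eq-sub} and Lemma \ref{lem-K} (2) give $0=\Theta(u,\bar u)\geq m\kappa/2$ for every unit vector $u\in\cV$. In both cases $\kappa\equiv0$.
\end{proof}

\section{Proof of Theorem \ref{thm-H}}\label{Sec-4}

The implication (1)$\Rightarrow$(2) is trivial. A gauge pulls back to a gauge under a holomorphic map, so (2)$\Rightarrow$(3) follows from Lemma \ref{lem-G} (2) and (3). This section proves (3)$\Rightarrow$(1). We put $n=\dim Y$.

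\subsection{A model over an elliptic curve}
Let $E$ be an elliptic curve with flat coordinate $g$. Let $L$ be a Hermitian line bundle on $E$ of degree at least $2$, with curvature $\sqrt{-1}\,dg\wedge d\bar g$. Choose a nowhere vanishing holomorphic section $e$ of $L^{\oplus2}$, and put $e'=\nabla_{\partial/\partial g}e$.

Let $W\to E$ be the fiber product of $2n$ copies of $\PP(L\oplus\mathcal O)$. It compactifies the vector bundle $\C^n\otimes L^{\oplus2}$. At a point $\zeta$ of this bundle we write a tangent vector as $v=(\theta,u)$, where $\theta=\partial g$ and $u=\nabla\zeta$ along a disc. For $x\in\C^n$, we put
\begin{gather*}
A=\theta\zeta-xe,\qquad B=u-xe',\qquad Q=2|A|^2+|B|^2,\\
s=|\zeta|^2/|e|^2,\qquad p=\br{\zeta,e}/|e|^2\in\C^n .
\end{gather*}

In this subsection, $\theta$ and $x$ are constant along discs. A \emph{vertical spray} is a smooth rule that gives the remaining components of $f''(0)$ as quadratic polynomials in $(v,x)$.

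A section $\xi$ of $L$ along a disc satisfies $\dbar\nabla\xi=\nabla\dbar\xi-|\theta|^2\xi$, and hence
\begin{equation}\label{eq-Boch}
\cL|\xi|^2=|\nabla\xi|^2+|\dbar\xi|^2+2\re\br{\nabla\dbar\xi,\xi}-|\theta|^2|\xi|^2 .
\end{equation}
We have $\dbar A=0$, $\nabla A=\theta B$, and $\dbar B=-\bar\theta A$. For the vertical spray defined by $\nabla B=0$, this gives
\begin{equation}\label{eq-Q}
\cL Q=-|\theta|^2(|A|^2+|B|^2),\qquad\partial Q=\theta\br{B,A}.
\end{equation}
The functions $s$ and $p$ are constant on the sections $\zeta=xe$. Differentiating them and substituting $(\theta\zeta,u)=(xe+A,xe'+B)$, we obtain
\begin{equation}\label{eq-sp}
\begin{gathered}
|\theta||\zeta-pe|+|x-\theta p|+|dp|\lesssim\sqrt Q,\qquad|\cL p|\lesssim|\theta|\sqrt Q,\\
|\partial s|\lesssim\sqrt{sQ},\qquad|\cL s|\lesssim(|u|+|\theta\zeta|)\sqrt Q .
\end{gathered}
\end{equation}

The next proposition compactifies this model and confines its zero set to $|p|\leq r$. We fix a background metric on $W$.

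\begin{prop}\label{prop-model}
There exist $r>0$, a smooth Hermitian form $\cH(v;x)$ on $T_W\oplus\C^n$, and a vertical spray independent of $x$ when $\theta=0$, with the following properties. Put $W_0=\{s\leq(1.05r)^2\}$, $\nu=\partial\cH/\partial\bar x$, and $\br v=|v|+|x|$. Put $\cE=\sqrt Q$ over $W_0$ and $\cE=\br v$ elsewhere.
\begin{enumerate}
\item[(a)] Near $W_0$, the spray is $\nabla B=0$, and
$$
\cH=\rho(s)Q+Z,\qquad Z=\int_0^s(|x|^2-\tau|\theta|^2)\,d\mu(\tau).
$$
Here $\rho>0$, and $\mu$ is a non-decreasing fourth power of a smooth function that vanishes exactly for $s\leq r^2$.
\item[(b)] $\cH\geq c\,\cE^2$ and $\cL\cH\leq-c\br v^2\cE^2+C|\nu|^4$.
\item[(c)] $\cL\cH<0$ if $\theta=0$, $x=0$, and $v\neq0$.
\end{enumerate}
\end{prop}

\begin{proof}
\setcounter{step}{0}
\begin{step}[A ruled surface]
We use an ansatz like that of Hitchin \cite{Hit75}, but with non-K\"ahler coefficients. On $\PP(L\oplus\mathcal O)$, put
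$$
b=\frac{|\zeta|^2}{1+|\zeta|^2},\qquad U=\frac{u}{1+|\zeta|^2},\qquad S_1=(2b+b^2)|\theta|^2+|U|^2 .
$$
Use the spray $\nabla u=2\bar\zeta u^2/(1+|\zeta|^2)$. We compute with $\upsilon=u/\zeta$, for which $\partial\log|\zeta|^2=\upsilon$, $\dbar\upsilon=-|\theta|^2$, and $\partial\upsilon=(2b-1)\upsilon^2$. The result is
\begin{align*}
-\cL S_1&=(1+2b)b(1-b)|\theta|^4+\bigl(1-6b(1-b)\bigr)|\theta|^2|U|^2+2|U|^4,\\
|\partial S_1|&=(1+2b)\sqrt{b(1-b)}\,|\theta|^2|U| .
\end{align*}
If the middle coefficient in the first formula is negative, then $1/6<b(1-b)\leq1/4$, and the discriminant is negative. Hence $\cL S_1<0$, except on vectors tangent to the sections $\zeta=0$ and $\zeta=\infty$.

We remove the exception at infinity. Put $\xi=1/\zeta\in L^{-1}$ and $\eta=\nabla\xi$. Let $\beta$ be the metric dual of a non-zero holomorphic section of $L$, and put $a=\dbar\beta$, the derivatives being taken in $g$. On $L^{-1}$ we have $\dbar\nabla=\nabla\dbar+1$ and $\nabla\beta=0$. Therefore
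$$
\nabla a=-\beta,\qquad\nabla\dbar a=-2a,\qquad\int_E|\dbar a|^2=2\int_E|\beta|^2 .
$$
So there is a function $\psi$ on $E$ such that $\psi_{g\bar g}-|\beta|^2+|\dbar a|^2/3$ is a negative constant.

Add $2\delta\re\br{\eta,\theta a}+\delta^2\psi|\theta|^2$ to $S_1$, and add $\delta\theta^2\beta$ to the prescribed value of $\nabla\eta$. Both terms are cut off outside a neighborhood of $\xi=0$. For $\theta=1$, we now have
$$
\cL S_1=-3|\xi|^2-|\eta|^2+2\delta\re\br{\xi,\dbar a}+\delta^2(\psi_{g\bar g}-|\beta|^2)+O(|\xi|^3+|\eta|^3+\delta^3).
$$
The quadratic part is negative definite in $(\xi,\eta,\delta)$. By compactness, for small $\delta>0$ only the vectors tangent to $\zeta=0$ remain exceptional.

Let $S$ be the sum of the forms $S_1$ over the $2n$ factors of $W$. Off the zero section, $S$ is positive definite and $\cL S<0$. Near the zero section, $S=(1+O(s))Q_0$ with $Q_0=2|\theta\zeta|^2+|u|^2$, and
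\begin{equation}\label{eq-25}
\cL S\leq-\tfrac25|\theta|^2S,\qquad|\partial S|\leq\tfrac25|\theta|S .
\end{equation}
By \eqref{eq-Q}, these two inequalities also hold for $Q$.
\end{step}

\begin{step}[A conformal factor]
Let $\sigma=\log(s+\iota)$ with $\iota\in\{0,1\}$. Since $s$ is the squared norm of a Hermitian metric on the bundle, there is a constant $C_0$ such that
$$
P:=\cL\sigma+C_0|\theta|^2\geq0,\qquad\|v\|^2:=|\theta|^2+\frac{|u|^2}{s+\iota}\lesssim|\theta|^2+P+|\partial\sigma|^2 .
$$
Let $\rho$ be a positive multiple of $\sqrt{T-\sigma}$, and put $k=1/(2(T-\sigma))$. Then $\partial\rho=-k\rho\,\partial\sigma$ and $\cL\rho=-\rho(k\cL\sigma+k^2|\partial\sigma|^2)$. Wherever \eqref{eq-25} holds and $k$ is small, we obtain
\begin{equation}\label{eq-conf}
\cL(\rho S)\leq-c\rho S\,(|\theta|^2+kP+k^2|\partial\sigma|^2)\leq-c'k^2\rho S\|v\|^2 .
\end{equation}
The same holds for $Q$ in place of $S$.

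Take a smooth function $\tilde\sigma$ off the zero section that equals $\log s$ near it. For large $T$, the form $S_*=\sqrt{T-\tilde\sigma}\,S$ satisfies $\cL S_*<0$ off the zero section, by \eqref{eq-conf} and compactness. Fix such a $T$.

For small $s_0$, we may assume that $S_*=\sqrt{T-\log s}\,Q_0$ on $\{s\leq s_0\}$, with the spray $\nabla u=0$. Indeed, interpolation on $\{s_0\leq s\leq2s_0\}$ causes a relative error $O(s_0)$, while the margin in \eqref{eq-conf} is of order $|\log s_0|^{-2}$.
\end{step}

\begin{step}[The inner form and the gluing]
Let $\mu_1$ be a non-decreasing fourth power of a smooth function, equal to $0$ exactly on $(-\infty,1/3]$ and equal to $1$ on $[2/3,\infty)$. For small $\e>0$, put
$$
\sigma=\log(1+s),\quad\rho=\sqrt{1-\e\sigma},\quad\mu=\e^{1/4}\mu_1(\e\sigma),\quad R^2=\exp(1/\e-T).
$$
Define $\cH=\rho Q+Z$ on $\{s\leq s_0R^2\}$, with the spray $\nabla B=0$. Thus $1+r^2=\exp(1/(3\e))$. On this region we have $k\leq1/(2T)$ and $\rho\geq\sqrt\e$. Direct differentiation gives
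\begin{equation}\label{eq-Z}
\cL Z=(|x|^2-s|\theta|^2)\,\cL\mu-\mu'(s)|\theta\,\partial s|^2 .
\end{equation}
By \eqref{eq-sp}, we have
$$
\bigl||x|^2-s|\theta|^2\bigr|\lesssim Q+|\theta|\sqrt{sQ},\qquad\sqrt s\,|\partial\sigma|\lesssim\sqrt Q,\qquad\sqrt s\,|\cL\sigma|\lesssim\sqrt Q\,\|v\| .
$$
On the support of $d\mu$, we have $\rho\geq1/2$ and $|\cL\mu|\lesssim\e^{1/4}(k|\cL\sigma|+k^2|\partial\sigma|^2)$. Hence
$$
\cL Z\leq C\e^{1/4}\rho Q\,(|\theta|^2+kP+k^2|\partial\sigma|^2),
$$
and this is absorbed by \eqref{eq-conf}.

Moreover, $\tau\mu'(\tau)\lesssim\e^{5/4}$ implies $Z\geq-C\e^{5/4}(\sqrt s\,|\theta|-|x|)^2\geq-C\e^{5/4}Q$. So, with a constant $c$ depending on $\e$,
\begin{equation}\label{eq-inner}
\cH\geq cQ,\qquad\cL\cH\leq-c|v|^2Q\qquad\text{on }\{s\leq s_0R^2\}.
\end{equation}
If $s>r^2$, $Q=0$, and $(v,x)\neq0$, then $Z>0$ and $\nu=\mu x\neq0$. Thus, for $s>r^2$, the form $\cH$ is positive definite, and $\cL\cH<0$ whenever $\nu=0$ and $(v,x)\neq0$.

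Now substitute $\zeta=R\tilde\zeta$ and $x=R\e^{1/8}\tilde x$. Note that $\int\tau\,d\mu\leq\exp(2/(3\e))$. On the annulus $\{s_0/2\leq\tilde s\leq s_0\}$, the form $\e^{-1/2}R^{-2}\cH$ converges smoothly to $S_*+|\tilde x|^2$ as $\e\to0$, and the sprays converge as well. Beyond the annulus, define $\cH=\e^{1/2}R^2(S_*+|\tilde x|^2)$, with the spray of $S_*$. On the annulus, interpolate the forms and the sprays. There $\nu=0$ implies $|\tilde x|=o(|v|)$. Hence, for small $\e$, we still have $\cL\cH<0$ when $v\neq0$ and either $\nu=0$ or $x=0$.

This proves (a) and (c). Off $W_0$, property (b) follows by compactness and homogeneity. On $W_0$, it follows from \eqref{eq-inner} and $|x|\lesssim|v|+|\nu|$. \qedhere
\end{step}
\end{proof}

From now on, the model is fixed. We multiply $p$ by a cut-off function equal to $1$ near $W_0$, obtaining a smooth map $p\colon W\to\C^n$ with $|p|\leq1.1r$. For $\gamma\in\C^n$, let $\Xi(\gamma)$ be the vertical vector field $\gamma e$, cut off in the same way.

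\subsection{From Finsler metrics to Hermitian metrics}

\begin{proof}[Proof of (3)$\Rightarrow$(1) in Theorem \ref{thm-H}]
Take $F$ and the spray $\Gamma$ from Proposition \ref{prop-F}. Choose a partition of unity on $Y$ consisting of fourth powers of smooth functions supported in charts. In Steps 1--4 we fix one member $\chi$, supported in a chart $U$. We construct a Hermitian form $h$ on $U\times(\PP^1)^N$ with the following property, where $w$ denotes the $T_Y$-component of a vector:
\begin{quote}
$(*)$ Over $\supp\chi$ we have $h\geq F$, and each vector with $w\neq0$ is tangent to a disc, lying over the $2$-jet $\Gamma(w)$, along which $\cL(\chi h)\leq\cL(\chi F)+\eta|w|^4$.
\end{quote}
Here $\eta>0$ is any prescribed number.

\setcounter{step}{0}
\begin{step}[Definition of $h$]
Dilate the chart by $1/\e$ and divide $F$ by $\e^2$. Then the spray is $\e\Gamma$, and each $y$-derivative of $F$, $\Gamma$, or $\chi$ carries a factor $\e$. It suffices to achieve
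$$
\cL(\chi(h-F))\leq o(\e^2)\qquad\text{for }|w|=1 .
$$
Put $\lambda=\log(1/\e)$. In Steps 1--4, all constants are independent of $\e$ and of the number $J$ below.

Choose linear forms $\theta_1,\dots,\theta_J$ on $\C^n$ of norm $\varrho=1.2\sqrt n/r$, forming a union of orthogonal bases. We write $\av$ for the average over $i=1,\dots,J$. The mean of $|w_1|$ on the unit sphere of $\C^n$ is at least $\sqrt\pi/(2\sqrt n)$. So, if the forms are sufficiently well equidistributed, every unit vector $w$ satisfies
\begin{equation}\label{eq-equi}
r\av|\theta_i(w)|\geq1.05,\qquad\av\,(|\theta_i(w)|^2+\e^2)^{-1}\lesssim\lambda .
\end{equation}

Pull back $W$ by each map $\theta_i\colon\C^n\to\C\to E$, and take the fiber product. Since $L$ is trivial on $\C$, the result is $\C^n\times(\PP^1)^N$ with $N=2nJ$. A point is written $(y,(z_i))$ with $z_i\in W$. A tangent vector is written $(w,(v_i))$, where $v_i\in T_W$ has base component $\theta_i(w)$. Put
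$$
p_i=p(z_i),\qquad m=\av\,p_i\otimes\theta_i\in\operatorname{End}(\C^n),\qquad\Theta=w-mw .
$$
The Hilbert--Schmidt norm of $m$ is at most $1.1r\varrho/\sqrt n=1.32<\sqrt2$. Hence the fixed space of $m$ has dimension at most one.

Near the set of such matrices with a fixed line, let $\ell(m)$ be a unit eigenvector of $(1-m)^*(1-m)$ for its smallest eigenvalue, which is simple. Define
$$
\Phi(w)=\sum_{j,k}F_{w_j\bar w_k}(y,\ell)\,w_j\bar w_k,\qquad
\gamma_i=\frac{n}{\varrho^2}\,\overline{\theta_i(\ell)}\,\br{w,\ell}\,(1-m)\Gamma(y,\ell).
$$
These expressions do not depend on the phase of $\ell$. We extend them to all $m$ by a fixed cut-off function equal to $1$ near that set.

By Euler's identity, $\cR=\Phi-F$ vanishes to second order on $\{\Theta=0\}$. As $\Theta$ is a submersion in $(m,w)$, the function $\cR$ is a real quadratic form in $\Theta$ with smooth coefficients. Similarly,
\begin{equation}\label{eq-gamma}
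\av\,\theta_i(w)\gamma_i=(1-m)\Gamma(y,w)+O(|\Theta|).
\end{equation}

Put $\hat v_i=v_i-\e\,\Xi(\gamma_i)$, which is linear in the tangent vector. For a small constant $\delta>0$, define
\begin{equation}\label{eq-h}
h_1=\min_{x_1,\dots,x_J\in\C^n}\Bigl(\av\cH(\hat v_i;x_i)+\delta\,|w-\av x_i|^2\Bigr),\qquad h=\Phi+\lambda^2h_1 .
\end{equation}
The expression being minimized is Hermitian and is positive definite in $(x_i)$. So $h_1$ and $h$ are smooth Hermitian forms.
\end{step}

\begin{step}[Estimates at the minimizer]
Fix a vector with $|w|=1$, and let $(x_i)$ be the minimizer in \eqref{eq-h}. We write $\theta_i$ for $\theta_i(w)$, and $\cE_i$, $\br{v_i}$ for the values at $(\hat v_i,x_i)$. Put
$$
D_i=\br{v_i}^2\cE_i^2,\qquad D=\av D_i .
$$
We will repeatedly use
$$
\cE_i\lesssim D_i^{1/4},\qquad|\theta_i|\cE_i\lesssim\sqrt{D_i},\qquad\br{v_i}\lesssim1+\cE_i,\qquad|x_i-\theta_ip_i|\lesssim\cE_i .
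$$

By minimality, $\partial\cH/\partial\bar x$ takes the same value $\nu=\delta(w-\av x_i)$ for all $i$. If $z_i\in W_0$, then $\nu=\mu x_i+O(\cE_i)$, and $\mu>0$ implies $|x_i|\geq r|\theta_i|-C\cE_i$. Therefore
$$
\re\br{\nu,x_i}\geq r|\theta_i||\nu|-C\sqrt{D_i}.
$$
This inequality is trivial if $z_i\notin W_0$. We average it, using \eqref{eq-equi} and $\re\br{\nu,\av x_i}\leq|\nu|$. This gives $|\nu|\lesssim\sqrt D$, with a constant independent of $\delta$.

Since also $|\nu|\lesssim\delta(1+D^{1/4})$, we have $|\nu|^4\lesssim\delta^2D$. We fix $\delta$ so small that the term $C|\nu|^4$ in Proposition \ref{prop-model} (b) is at most $cD/2$. Note that $|\nu|\lesssim D^{1/4}$ as well.

Next, $|\Theta|\lesssim|\nu|+\av\cE_i$. It follows that $|\Theta|^2\lesssim h_1$, and so $h\geq F$ for small $\e$. The Cauchy--Schwarz inequality with the weight $|\theta_i|^2+\e^2$, together with \eqref{eq-equi}, gives
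\begin{equation}\label{eq-Theta}
|\Theta|\lesssim\min\bigl\{1,\ D^{1/4},\ \sqrt\lambda\,(\sqrt D+\e^2)\bigr\}.
\end{equation}

Put $\omega_i=|\zeta_i-p_ie|+\sqrt{\mu(s(z_i))}$ if $z_i\in W_0$, and $\omega_i=1$ otherwise. These numbers are bounded, and $|\theta_i|\omega_i^2\lesssim\cE_i+|\nu|$. The Cauchy--Schwarz inequality with the weight $|\theta_i|+\e$ gives $\av\omega_i\lesssim\lambda(D^{1/8}+\e^{1/2})$. Hence
\begin{equation}\label{eq-Omega}
\begin{gathered}
\Omega_i:=\omega_i+D_i^{1/4}+D^{1/4}+\e\qquad\text{satisfies}\\
\Omega:=(\av\Omega_i^2)^{1/2}\lesssim\lambda\,(D^{1/16}+D^{1/4}+\e^{1/4}).
\end{gathered}
\end{equation}
\end{step}

\begin{step}[The disc]
We take $y''(0)=\e\Gamma$. Thus $\partial\theta_i=\e\alpha_i$, where $\alpha_i=\theta_i(\Gamma)$. Put
$$
x_i(t)=x_i+\e t(\theta_i\gamma_i+\alpha_ip_i),\qquad\cH_i(t)=\cH(\hat v_i(t);x_i(t)).
$$
If $z_i\in W_0$, choose the vertical second derivative of $z_i(t)$ so that $\nabla B=0$, where $B$ is formed from $\hat v_i(t)$ and $x_i(t)$. Otherwise, choose it so that the vertical part of $\partial\hat v_i$, in a local holomorphic trivialization, is the value of the vertical spray at $(\hat v_i,x_i)$.

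By \eqref{eq-sp}, we have
$$
|\partial p_i-\e\gamma_i|+|\dbar p_i|\lesssim\cE_i+\e\omega_i,\qquad|\cL p_i|\lesssim\sqrt{D_i}+\e\br{v_i}+\e^2 .
$$
Using \eqref{eq-gamma} and $\partial\Theta=\e(1-m)\Gamma-\av\theta_i\partial p_i$, we deduce
\begin{equation}\label{eq-m}
\begin{gathered}
|dm|+|d\gamma_i|\lesssim D^{1/4}+\e,\qquad|d\Theta|\lesssim\sqrt D+\e\Omega,\\
|\cL m|+|\cL\gamma_i|+|\cL\Theta|\lesssim\sqrt D+\e .
\end{gathered}
\end{equation}
\end{step}

\begin{claim}\label{claim-err}
With the constants $c,C$ of Proposition \ref{prop-model} (b), we have
\begin{gather*}
\cL\cH_i\leq-cD_i+C|\nu|^4+O\bigl(\e\Omega_i(\sqrt{D_i}+\sqrt D+\e)\bigr),\\
|\partial\cH_i|\lesssim D_i^{3/4}+\e\Omega_i(1+D_i^{1/4}),\qquad\cH_i\lesssim\sqrt{D_i}+\omega_i .
\end{gather*}
\end{claim}

\begin{proof}[Proof of Claim \ref{claim-err}]
We compare our disc with the disc of Proposition \ref{prop-model} for the data $(\hat v_i,x_i)$. We drop the index $i$, except on $D_i$ and $\Omega_i$.

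Suppose first that $z\in W_0$. The choice of $x(t)$ gives
$$
\dbar A=0,\quad\nabla A=\theta B+\e\alpha(\zeta-pe),\quad\nabla B=0,\quad\dbar B=-\bar\theta A-\e(\dbar\gamma)e .
$$
By \eqref{eq-Boch}, the quantity $\cL Q$ changes by
$$
O\bigl(\e\omega|\theta|\cE+\e^2\omega^2+\e(|\theta||d\gamma|+|\cL\gamma|)\cE+\e^2|d\gamma|^2\bigr).
$$
The quantity $\partial Q=O(|\theta|\cE^2)$ changes by $O(\e(\omega+|d\gamma|)\cE)$. The quantity $\partial s=O(\cE)$ changes by $O(\e)$, and $\cL s$ changes by $O(\e\br v+\e^2)$.

The variation of $x$ and $\theta$ adds $O(\e|\partial\mu|\br v+\e^2\mu)$ to the right-hand side of \eqref{eq-Z}. Also,
$$
\partial Z=(|x|^2-s|\theta|^2)\,\partial\mu+O(\e\mu\br v).
$$
Here $\bigl||x|^2-s|\theta|^2\bigr|\lesssim\sqrt{D_i}$, and $\mu+|\mu'|+|\mu''|\lesssim\omega$ because $\mu$ is a fourth power. Substitute these bounds and \eqref{eq-m} into \eqref{eq-Z} and into $\cL(\rho Q)=\rho\,\cL Q+2\re(\dbar\rho\,\partial Q)+Q\,\cL\rho$. Each error term is then $O(\e\Omega_i(\sqrt{D_i}+\sqrt D+\e))$. The other two estimates follow from the same bounds.

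Suppose now that $z\notin W_0$, so that $\omega=1$ and $\br v=D_i^{1/4}$. In local holomorphic coordinates, $\partial z$, $\partial\theta$, and $\partial x$ change by $O(\e)$. Moreover,
$$
|\dbar\hat v|\lesssim\e(\br v+|d\gamma|+\e),\qquad|\cL\hat v|\lesssim\e\bigl((\br v+|d\gamma|+\e)^2+|\cL\gamma|\bigr).
$$
The form $\cH$ is quadratic in $(\hat v,x)$ with smooth coefficients, and the spray is $O(\br v^2)$. The estimates follow from the chain rule and \eqref{eq-m}.
\end{proof}

\begin{step}[Proof of $(*)$]
Let $\tilde h_1(t)$ be the expression minimized in \eqref{eq-h}, evaluated at $x_i(t)$. Along the disc we have $h_1\leq\tilde h_1$, with equality at $t=0$. So $\cL(\chi h_1)\leq\cL(\chi\tilde h_1)$.

By \eqref{eq-gamma}, we have $\partial(w-\av x_i)=O(\e|\Theta|)$. Averaging Claim \ref{claim-err}, and using \eqref{eq-Theta} and \eqref{eq-m}, we obtain
\begin{align*}
\cL\tilde h_1&\leq-cD+C\e\Omega(\sqrt D+\e),\\
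|\cL\cR|&\lesssim|d\Theta|^2+|\Theta|(\sqrt D+\e)\lesssim\e^2\Omega^2+\sqrt\lambda\,(\sqrt D+\e^2)(\sqrt D+\e),\\
|\partial\tilde h_1|+|\partial\cR|&\lesssim D^{3/4}+\e\Omega(1+D^{1/4}),\\
\tilde h_1+|\cR|&\lesssim\sqrt D+\Omega .
\end{align*}
Since $\chi$ is a fourth power, $|\partial\chi|\lesssim\e\chi^{3/4}$ and $|\cL\chi|\lesssim\e^2\chi^{1/2}$. Recall that $h-F=\lambda^2h_1+\cR$. By \eqref{eq-Omega}, we get
$$
\cL(\chi(h-F))\leq\chi\bigl(-c\lambda^2D+C\sqrt\lambda\,(D+\e\sqrt D)\bigr)+C\lambda^4\sum\e^a(\chi D)^b .
$$
The last sum is finite, and its exponents satisfy $0\leq b\leq3/4$ and $a+2b>2$. By Young's inequality, each term $\lambda^4\e^a(\chi D)^b$ is at most $\chi D+o(\e^2)$. Also,
$$
C\sqrt\lambda\,\e\sqrt D\leq\frac c2\lambda^2D+\frac{C'\e^2}{\lambda}.
$$
Hence $\cL(\chi(h-F))\leq o(\e^2)$, uniformly. This proves $(*)$.
\end{step}

\begin{step}[The global metric]
Apply $(*)$ to each member $\chi_j$ of the partition of unity, with a separate set of factors $\PP^1$ for each $j$. From now on these data are fixed, and constants may depend on them. The sum $h=\sum_j\chi_jh^{(j)}$ of the resulting forms is a Hermitian form on $X=Y\times(\PP^1)^N$, and $h\geq F$. If $\eta$ is small, each vector $v=(w,u)$ with $w\neq0$ is tangent to a disc along which $\cL h\leq-c|w|^4$.

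It remains to add a term in the vertical directions. For each copy of $W$, the restriction of $\cH$ to $\theta=0$, $x=0$ is a family of metrics on $(\PP^1)^{2n}$ parametrized by $g\in\C$. Extend the function $g=\theta_i(y)$ smoothly from a neighborhood of $\supp\chi_j$ to $Y$. Let $h_0(u)$ be the sum of the resulting fiber metrics.

Over $Y\setminus\supp\chi_j$, use the vertical spray with $\theta=0$ in the factors belonging to $j$. Over $\supp\chi_j$, the second derivatives chosen in Step 3 differ from this spray by $O(|w||v|)$, because the spray is independent of $x$ when $\theta=0$. Proposition \ref{prop-model} (c) therefore gives
$$
\cL h_0\leq-c|u|^4+C|w||v|^3 .
$$
For small $\delta'>0$, the form $h+\delta'h_0$ is a Hermitian metric, and $\cL(h+\delta'h_0)\leq-c'|v|^4$ along our discs. By \eqref{eq-disc}, its holomorphic sectional curvature is bounded below by a positive constant where $w\neq0$. By continuity, it is positive everywhere. \qedhere
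\end{step}
\end{proof}

\section{Proof of Theorem \ref{thm-S} and Corollary \ref{cor}}\label{Sec-5}

The idea is that, for large $m$, a gauge on $S^{[m]}$ sees only the mean velocity field of the $m$ points. As in Abel's theorem, it then sees only the pairing of this field with holomorphic $1$-forms.

\begin{proof}[Proof of Theorem \ref{thm-S}]
Suppose that $S^{[m]}$ has a non-zero gauge $G_m$ for infinitely many $m$. We pass to subsequences freely. Fix a Hermitian metric on $S$ and a finite atlas such that each point lies well inside some chart. Straight discs are taken in these charts.

For a configuration $x=(x_i)$ of $m$ distinct points and a vector $v=(v_i)$, put $\|v\|=\max_i|v_i|$. A disc $f$ in $\operatorname{Sym}^mS$ centered at such a configuration lifts to $S^{[m]}$. Therefore
\begin{equation}\label{eq-mean}
\log G_m(f'(0))\leq\frac1{2\pi}\int_0^{2\pi}\log G_m\bigl(f'(e^{\sqrt{-1}\vartheta})\bigr)\,d\vartheta .
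\end{equation}

\setcounter{step}{0}
\begin{step}[Spreading the points]
Consider the discs
\begin{equation}\label{eq-quad}
f_i(t)=x_i+tv_i+t^2a_i .
\end{equation}
The diagonals of $S^m$ have real codimension $4$. For any $x\in S^m$, a general small $a$, and $v=0$, the boundary circle of this disc avoids them. The same then holds for nearby $x$ and small $v$. By \eqref{eq-mean} and compactness, $G_m/\|v\|$ is bounded. By Lemma \ref{lem-G} (2), we can normalize its supremum to be $1$.

Thus there are $(x^m,v^m)$ with $\|v^m\|$ bounded and $\liminf G_m(x^m,v^m)>0$. We may assume that
$$
\frac1m\sum_i\delta_{x_i^m}\to\mu,\qquad\frac1m\sum_iv_i^m\delta_{x_i^m}\to\nu
$$
weakly. We claim that we may further assume that $\mu$ and $\nu$ have continuous densities, and that the density of $\mu$ is positive.

Scale $v^m$ to be small. Choose the $a_i$ in \eqref{eq-quad} independently at random, according to a smooth density that is supported near $0$ and positive on a fixed ball. Almost surely, they are asymptotically independent of the $x_i$, the $v_i$, and the charts used. By \eqref{eq-mean} and Fatou's lemma, we have $\limsup G_m(f'(t))>0$ for almost every $t$ with $|t|=1$.

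Replace $(x^m,v^m)$ by $(f(t),f'(t))$ for a general such $t$. The new limit measures have smooth densities. The density of the new $\mu$ is positive on a neighborhood, of fixed radius, of the old support. Finitely many repetitions prove the claim.
\end{step}

\begin{step}[The limit functional]
Fix the configurations $x^m$. Consider the space of bounded sequences $v=(v^m)$ of tangent vectors at $x^m$, with the seminorm $\|v\|=\limsup\|v^m\|$. Let $P$ be the upper semi-continuous regularization of $v\mapsto\limsup G_m(x^m,v^m)$. Then $P$ is homogeneous and $P(v)\leq\|v\|$. By Lemma \ref{lem-G} (1) and Fatou's lemma, $\log P$ is subharmonic on complex lines.

Call $\alpha$ \emph{null} if $P(v+c\alpha)=P(v)$ for all $v$ and all $c\in\C$. By Liouville's theorem, it suffices that $P$ be bounded on each line $v+\C\alpha$. The null vectors form a closed linear subspace.

We show that $\alpha$ is null if $\frac1m\sum_i\alpha_i^m\delta_{x_i^m}\to0$ weakly. Suppose first that $\alpha^m$ is supported on disjoint pairs of points at distance at most $\delta_m\to0$, with opposite values on each pair in some chart. We estimate $G_m(v+c\alpha)$. By homogeneity, we may assume that all the velocities are small. A pair has positions $b\pm z$ and velocities $b'\pm a$, where $|b'|\lesssim\|v^m\|$.

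First move all points on straight discs of radius $\rho=\delta_m^{1/2}$. At a boundary point $t$, the pair is $b_1\pm z_1$, with $z_1=z+ta=O(\rho)$. Next move it by the disc
$$
\tau\longmapsto\Bigl\{b_1+\tau b'\pm\sqrt{1+2\tau/t}\,\bigl(z_1-\tau z/t\bigr)\Bigr\}\in\operatorname{Sym}^2S,\qquad|\tau|\leq1,
$$
and move the unpaired points on straight discs. The initial velocities of the pair are $b'\pm a$, and its velocities on $|\tau|=1$ are $b'+O(\rho^{1/2})$. Two applications of \eqref{eq-mean} give $P(v+c\alpha)\leq C\|v\|$. Hence $\alpha$ is null.

For a general $\alpha$, partition $S$ into cells that shrink sufficiently slowly as $m\to\infty$. As $\mu$ has positive density, the averages of $\alpha^m$ over the cells tend to $0$ uniformly. So we may assume that its sum over each cell is zero.

Real numbers with sum zero and absolute value at most $1$ can be ordered so that all partial sums have absolute value at most $1$. Write each number as a difference of consecutive partial sums, and separate the even indices from the odd ones. Doing this for each real coordinate, we express $\alpha$ as a sum of eight vectors of the type treated above. So $\alpha$ is null.

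Let $\mathcal C$ be the Banach space of $T_S$-valued measures with continuous density. Each $\nu'\in\mathcal C$ is the limit measure of the sequence $v_i^m=(d\nu'/d\mu)(x_i^m)$. Thus $P$ descends to $\mathcal C$, and the null elements form a closed subspace of $\mathcal C$. By Step 1, we have $P(\nu)>0$.
\end{step}

\begin{step}[Null measures]
Let $(z,w)$ be any local holomorphic coordinates, with Lebesgue measure $dV$. Let $\chi\geq0$ be a test function. For small $a>0$, let $\chi_a$ be the average of $\chi$ over the circles of radius $a$ in the variable $z$. We show that
$$
\alpha=(\chi-\chi_a)\,\partial_z\,dV
$$
is null. Define $\alpha_k$ in the same way, with the circle replaced by the $k$ points $z^k=a^k$. Then $\alpha_k\to\alpha$ in $\mathcal C$.

Consider the disc in $\operatorname{Sym}^{k+1}S$ on which $w$ is constant and $z$ runs over the roots of
$$
z(z^k-a^k)=-2^ka^{k+1}t,\qquad|t|\leq1,\quad k\geq2 .
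$$
At $t=0$, the root $0$ has velocity $2^ka$, and the other $k$ roots have velocity $-2^ka/k$. All roots satisfy $|z|<2a$. On $|t|=1$ we have $|z^k-a^k|\geq2^{k-1}a^k$, so the roots are simple and $|dz/dt|\leq2a$.

Any nearby initial positions and velocities are realized by a nearby disc. To see this, perturb the polynomial, and let $w$ be a polynomial in $z$ that is affine in $t$, using Lagrange interpolation.

Among the points of $x^m$, select disjoint groups of $k+1$ points, each within $o(1)$ of a translate of the initial configuration. We arrange that their centers have limit distribution $c_0k^{-1}\chi\,dV$. If $c_0$ is small, independently of $k$, then the selected points have limit distribution at most $\mu/2$. The initial velocities of the discs above have limit measure $K_k\alpha_k$, where $K_k=c_02^ka/k\to\infty$.

A small $\nu'\in\mathcal C$ can be realized by small velocities on the unselected points, which we move on straight discs. We may also rotate the parameter $t$ on the groups. By \eqref{eq-mean}, we get $P(\nu'+c\alpha_k)\leq C$ for $|c|=K_k$. By the maximum principle, this holds for all $|c|\leq K_k$. Here $C$ and the required smallness of $\nu'$ are independent of $k$.

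Now write $\nu'+c\alpha=(\nu'+c(\alpha-\alpha_k))+c\alpha_k$ and let $k\to\infty$. We find that $P$ is bounded on $\nu'+\C\alpha$ for small $\nu'$, and hence for all $\nu'$ by homogeneity. So $\alpha$ is null.
\end{step}

\begin{step}[Conclusion]
Since $P(\nu)>0=P(0)$, the measure $\nu$ is not null. By the Hahn--Banach theorem, there is a non-zero $(1,0)$-form $\eta$ with distribution coefficients that annihilates all null measures. Letting $a\to0$ in Step 3, we obtain $\partial_z\partial_{\bar z}(\eta(\partial_z))=0$ in all local coordinates. In other words,
$$
V\bar V(\eta(V))=0
$$
for every nowhere vanishing local holomorphic vector field $V$.

Replace $V$ by $gV$, where $g$ is a holomorphic unit with $Vg\neq0$. This gives $|g|^2(Vg)\,\bar V(\eta(V))=0$. Hence $\bar V(\eta(V))=0$ for all $V$, and $\dbar\eta=0$ by polarization. So $\eta$ is a non-zero holomorphic $1$-form on $S$, a contradiction. \qedhere
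\end{step}
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $S\subset\PP^3$ be a smooth quintic surface, and put $Y=S^{[m]}$. The variety $Y$ is smooth and projective, and the Hilbert--Chow morphism is crepant \cite{Fog68, Bea83}. Since $K_S$ is ample, $K_Y$ is nef and big. Since $H^0(S,\Omega^1_S)=0$, Theorems \ref{thm-S} and \ref{thm-H} give the required metric on $Y\times(\PP^1)^N$ for large $m$ and a suitable $N$. This product is not rationally connected, because $Y$ is not uniruled.

Next let $S$ be a non-projective K3 surface. Then $S^{[m]}$ is K\"ahler \cite{Bea83, Var89}. It is not projective, since it contains a blow-up of $S$. The same two theorems apply to $S^{[m]}$ and give the second example.
\end{proof}

\end{document}
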